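\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{R}^{3\times3}}
\newcommand{\Mp}{\mathbb{R}^{3\times3}_+}
\newcommand{\Sym}{\mathrm{Sym}_0}
\newcommand{\Sph}{\mathbb{S}^2}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Singular minimizers in nonlinear elasticity]{Minimizers with degenerate Jacobian in three-dimensional nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth, frame-indifferent, isotropic and strongly polyconvex stored energies in three dimensions for which a displacement problem with smooth data has a unique minimizer whose Jacobian tends to zero at an interior point. For other smooth data the minimizer is not Lipschitz. This gives a negative answer to a question of Ball. The main step is a non-Lipschitz homeomorphism which minimizes $\int\|\nabla u\|^p$ for an orthogonally invariant matrix norm.
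\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of minimizers $y:\Omega\to\R^3$ of the elastic energy
\begin{equation}\label{funct}
\mathcal W(y):=\int_\Omega W(\nabla y)\,dx .
\end{equation}
Here $\Omega\subset\R^3$ is a bounded domain, $W$ is finite on $\Mp:=\{Q\in\M:\det Q>0\}$, and $W=+\infty$ elsewhere. The existence theory of Ball~\cite{Ball77} rests on the following notion, which implies Morrey's quasiconvexity.

\begin{definition}
$W$ is polyconvex if $W(Q)=g(Q,\cof Q,\det Q)$ on $\Mp$ for a convex function $g$ on $\M\times\M\times(0,\infty)$. It is strongly polyconvex if $W-\epsilon|\cdot|^2$ is polyconvex for some $\epsilon>0$.
\end{definition}

For finite, strongly quasiconvex integrands, minimizers are regular outside a closed null set. This was proved by Evans~\cite{Evans} for power growth, and by Diening, Lengeler, Stroffolini and Verde~\cite{DLSV} for general growth. The dimension of the singular set is estimated in~\cite{DFKMS}. If the integrand is a suitable convex function of $|\nabla y|$ alone, the singular set is empty~\cite{Uhl,DSV}. In general it is not, as Ne\v cas~\cite{Necas} discovered. For maps $\R^n\to\R^N$ and uniformly convex integrands, \v Sver\'ak and Yan~\cite{SY} found non-Lipschitz minimizers with $(n,N)=(3,5)$ and $(4,3)$, and Mooney and Savin~\cite{MS} found a singular Lipschitz minimizer with $(n,N)=(3,2)$. Guerra and Tione~\cite{GT} recently gave a strongly polyconvex example with $(n,N)=(2,6)$.

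None of these examples is a problem of elasticity. There $n=N=3$, the energy is invariant under rotations and blows up as $\det Q\to0$, and deformations have to be injective. It is natural to hope that this structure restores regularity. In his list of open problems, Ball asked when minimizers of~\eqref{funct} are smooth \cite[Problem~3]{Ball02}, and whether under reasonable growth conditions they satisfy
\begin{equation}\label{jac}
\det\nabla y\ge\epsilon\quad\text{a.e., for some }\epsilon>0
\end{equation}
\cite[Problem~6]{Ball02}. Smoothness is known, under suitable hypotheses, for small data~\cite{Zhang}, and~\eqref{jac} is known for energies containing second gradients~\cite{HK}. The singular solutions of elasticity that we are aware of have a cause in the growth or in the boundary conditions. Cavitation~\cite{Ball82} requires growth below the dimension. The planar minimizers of Foss, Hrusa and Mizel~\cite{FHM} are singular at a boundary point. The planar equilibria with vanishing Jacobian in~\cite{BOP,BY} have boundary values that cover a circle twice.

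We consider stored energies with the following properties, where $p>3$:
\begin{enumerate}[label={\bf (H\arabic*)}]
\item\label{H1} $W\in C^\infty(\Mp)$ and $W\ge0$;
\item\label{H2} $W$ is frame-indifferent and isotropic, that is, $W(R_1QR_2)=W(Q)$ for $R_1,R_2\in SO(3)$;
\item\label{H3} $W$ is strongly polyconvex;
\item\label{H4} $1+W(Q)\sim|Q|^p+|Q^{-1}|^p\det Q$;
\item\label{H5} $|DW(Q)Q^T|+|Q^TDW(Q)|\le c\,(1+W(Q))$.
\end{enumerate}
By~\ref{H4} we have $1+W(Q)\ge c\,(\det Q)^{1-p/3}$. This is also the growth which forces deformations of finite energy to be homeomorphisms, see Theorem~\ref{thm:ball}. Condition~\ref{H5} is the growth condition on the stress used in~\cite{Ball02}.

Our energies can be made to agree with a given model on any bounded range of strains. Let $W_0$ satisfy \ref{H1}--\ref{H3} and, for some $p_0\geq 2$,
\begin{equation}\label{W0}
W_0(Q)+|DW_0(Q)Q^T|+|Q^TDW_0(Q)|\le c\,\big(|Q|^{p_0}+(\det Q)^{-p_0}\big).
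\end{equation}
An example is the neo-Hookean energy $|Q|^2+2(\det Q)^{-1}-5$. Let $B$ be the unit ball of $\R^3$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $W_0$ be as above and let $\mathcal K\subset\Mp$ be compact. For every sufficiently large $p$ there are a stored energy $W\ge W_0$ satisfying \ref{H1}--\ref{H5} with $W=W_0$ on $\mathcal K$, a number $\beta\in(0,1)$ and two homeomorphisms $y_+,y_-$ of $\R^3$ such that the following holds.
\begin{enumerate}[label=\rm(\roman*)]
\item $y_+$ and $y_-$ are positively homogeneous of degree $\beta$ and $1/\beta$, respectively, and are smooth diffeomorphisms of $\R^3\setminus\{0\}$.
\item Their restrictions to $\partial B$ extend to smooth orientation-preserving embeddings of $\overline B$.
\item Each of them has finite energy on $B$ and is the unique minimizer of $\mathcal W$ among all maps in $W^{1,1}(B,\R^3)$ with the same boundary values.
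\end{enumerate}
\end{theorem}

The proof is given at the end of Section~\ref{sec:energy}. By homogeneity,
\[
|\nabla y_+(x)|\sim|x|^{\beta-1},\qquad \det\nabla y_-(x)\sim|x|^{3(1/\beta-1)} .
\]

\begin{corollary}
Under \ref{H1}--\ref{H5}, a global minimizer on a ball whose boundary values are those of a smooth diffeomorphism need not be locally Lipschitz, and need not satisfy~\eqref{jac} even locally. This remains so if $1+W$ is required to dominate any given powers of $|Q|$ and of $1/\det Q$.
\end{corollary}

Both maps come from a single example for a convex integrand. We call a norm on $\M$ \emph{invariant} if $\|R_1QR_2\|=\|Q\|$ for $R_1,R_2\in O(3)$. We call it \emph{regular} if its square is smooth with positive definite Hessian away from~$0$.

\begin{theorem}\label{thm:convex}
For every sufficiently large $p$ there are a regular invariant norm $\|\cdot\|$, a number $\beta\in(1-\frac1p,1)$ and a homeomorphism $u$ of $\R^3$ with the following properties. The map $u$ is positively homogeneous of degree $\beta$ and is a smooth orientation-preserving diffeomorphism of $\R^3\setminus\{0\}$. On every bounded open set $\Omega$ it is the unique minimizer of $\int_\Omega\|\nabla\cdot\|^p\,dx$ in $u+W^{1,p}_0(\Omega,\R^3)$. Moreover, $u\to\mathrm{id}$ in $C^2_{\rm loc}(\R^3\setminus\{0\})$ as $p\to\infty$.
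\end{theorem}

The integrand $\|\cdot\|^p$ satisfies all the assumptions of~\cite{DLSV} for the N-function $t^p$. So the partial regularity proved there cannot be improved even to Lipschitz continuity for convex, frame-indifferent, isotropic integrands with $n=N=3$.

As in \cite{Necas,SY,MS}, we choose a solution first and fit the integrand to it. Those papers extend an integrand from a submanifold of high codimension in the space of matrices. An invariant homogeneous integrand depends on only two variables, so we argue differently. For $p\to\infty$ and maps close to the identity, the Euler--Lagrange system becomes an incompressible small-strain system, and the defect $1-\beta$ of the homogeneity becomes the coefficient of a logarithm in the pressure. In Sections~\ref{sec:limit}--\ref{sec:core} we construct an axisymmetric solution of this limit system. It is a small perturbation of a uniaxial strain, except near a thin soft cone around one half of the axis. In Section~\ref{sec:finite} we return to finite $p$ by the implicit function theorem, with the integrand among the unknowns. Finally, $y_+$ and $y_-$ are multiples of $u$ and $u^{-1}$. Exchanging the reference and the deformed configuration is a classical device~\cite{Shield}. It was used in~\cite{AIMO} to reduce a polyconvex minimization problem to a convex one, and it serves the same purpose here.

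Our energies are constructed for the purpose, and the threshold for $p$ is not explicit. We make no claim about a particular classical model or about the planar case. The question whether minimizers always satisfy the weak Euler--Lagrange equations \cite[Problem~5]{Ball02} is not settled by these examples.

\section{Notation and preliminary results}\label{sec:notation}

The letters $c,C$ denote positive constants that may vary. We write $f\sim g$ if $cf\le g\le Cf$. Homogeneous always means positively homogeneous. By $\Sym$ we denote the symmetric trace-free $3\times3$ matrices, by $P^D$ the orthogonal projection of $P\in\M$ onto $\Sym$, and by $\varepsilon(v)$ the symmetric gradient. We put $a\odot b:=\frac12(a\otimes b+b\otimes a)$.

We use von Neumann's theorem in the following form, see \cite[Theorem~IV.2.1]{Bhatia}. Let $g$ be convex, symmetric, homogeneous of degree one and increasing in each variable on $[0,\infty)^3$. Then $g$, evaluated at the singular values, is an invariant norm. The next lemma is a homogeneous version of a smoothing argument of Ghomi~\cite{Ghomi}.

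\begin{lemma}\label{lem:smooth}
Let $N$ be an invariant norm such that $N^2$ is smooth with positive definite Hessian near a compact set $\mathcal C\subset\M\setminus\{0\}$. Then some regular invariant norm coincides with $N$ near $\mathcal C$.
\end{lemma}

\begin{proof}
Let $\rho$ be a radial mollifier on the space of linear maps $L:\M\to\M$, and put
\[
g_\epsilon(Q):=\epsilon|Q|^2+\int N^2(Q+\epsilon LQ)\,\rho(L)\,dL .
\]
This function is uniformly convex and homogeneous of degree two. The integral equals $\int N^2(Q+\epsilon|Q|Z)\tilde\rho(Z)\,dZ$ for a radial mollifier $\tilde\rho$ on $\M$. Hence $g_\epsilon$ is invariant and smooth away from $0$, and $g_\epsilon\to N^2$ in $C^2_{\rm loc}$ where $N$ is smooth. Choose an invariant cut-off function $\chi$, homogeneous of degree zero, which equals $1$ near $\mathcal C$ and is supported where $N^2$ is smooth with positive definite Hessian. For small $\epsilon$ the Hessian of $\chi N^2+(1-\chi)g_\epsilon$ is positive definite away from $0$. The square root of this function is the required norm.
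\end{proof}

The following is contained in \cite[Theorems~1 and~2]{Ball81}.

\begin{theorem}[Global invertibility]\label{thm:ball}
Let $y_0:\overline B\to\R^3$ be continuous and injective, and let $y_0(B)$ be a Lipschitz domain. Let $p>3$ and let $y\in W^{1,p}(B,\R^3)$ satisfy $y=y_0$ on $\partial B$, $\det\nabla y>0$ a.e.\ and $\int_B|(\nabla y)^{-1}|^p\det\nabla y\,dx<\infty$. Then $y$ is a homeomorphism of $\overline B$ onto $y_0(\overline B)$, and the change of variables formula holds for $y$. Moreover, $y^{-1}\in W^{1,p}(y_0(B),\R^3)$ and $\nabla(y^{-1})=(\nabla y)^{-1}\circ y^{-1}$ a.e.
\end{theorem}

We also need two facts on first order equations whose leading coefficient vanishes. A smooth function is \emph{flat} at a point if it vanishes there with all its derivatives.

\begin{lemma}\label{lem:ode}
Let $\alpha$ and $E$ be smooth functions on a compact interval $J$.
\begin{enumerate}[label=\rm(\alph*)]
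\item Suppose that $\alpha(x_0)=0$, $|x-x_0|\le K|\alpha(x)|$ on $J$ and $\|E\|_{C^1}\le K\eta$. If $\eta$ is small in terms of $K$, then $\alpha a'+Ea=E(x_0)$ has a smooth solution with $a(x_0)=1$ and
\[
a'=\frac{E(x_0)-E}{\alpha}+O(\eta^2).
\]
It depends continuously on $x_0$ and on $\alpha,E\in C^1(J)$.
\item Let $J=[x_0,x_1]$. Suppose that $E>0$, that $\alpha<0$ on $(x_0,x_1]$, and that $\alpha$ and $E-E(x_0)$ are flat at $x_0$. If $\alpha a'+Ea=c_*$ on $(x_0,x_1]$ for a constant $c_*$, then $a-c_*/E(x_0)$ extends smoothly to $J$ and is flat at $x_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The equation for $z=a'$ is
\[
z(x)=\frac{E(x_0)-E(x)}{\alpha(x)}-E(x)\,\frac{x-x_0}{\alpha(x)}\int_0^1z\big(x_0+s(x-x_0)\big)\,ds .
\]
The first term is $O(\eta)$. The linear operator in the second has norm at most $K^2\eta<\frac12$ on $C^0(J)$. It is also a contraction on $C^m(J)$ for the norm $\sum_{j\le m}\epsilon^j\|z^{(j)}\|_\infty$, if $\epsilon$ is small depending on $m$ and the data. The claims follow.

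(b) The function $z=a-c_*/E(x_0)$ solves $\alpha z'+Ez=g$ with $g$ flat at $x_0$. That is, $z'=\frac{E}{|\alpha|}(z-\frac gE)$. Since $E/|\alpha|$ is not integrable at $x_0$, variation of constants gives $\limsup_{x\to x_0}|z(x)|\le\sup_{(x_0,x')}|g/E|$ for every $x'>x_0$. Thus $z\to0$. The derivative $z^{(j)}$ solves an equation of the same form, with $E+j\alpha'$ in place of $E$. This coefficient is positive near $x_0$, and by induction the right-hand side tends to zero. Hence $z^{(j)}\to0$ for all $j$.
\end{proof}

\section{The limit problem}\label{sec:limit}

Let $\lambda(S)\ge0$ be the largest eigenvalue of $S\in\Sym$, and define
\[
\nu(S):=\Big(\mu|S|^2+\tfrac32(1-\mu)\lambda(S)^2\Big)^{1/2},\qquad\mu:=\tfrac1{500}.
\]
The function $\nu$ is convex, homogeneous of degree one and invariant under orthogonal conjugation. Where $\lambda$ is a simple eigenvalue, with unit eigenvector $n$, the function $\nu^2$ is smooth with positive definite Hessian, and
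\begin{equation}\label{T}
T(S):=D\big(\tfrac12\nu^2\big)(S)=\mu S+\tfrac32(1-\mu)\lambda\,\big(n\otimes n-\tfrac13I\big).
\end{equation}
At such a point $H=\phi\circ\nu$ has positive definite Hessian if $\phi'(\nu)>0$ and $\phi''(\nu)>0$, and $DH=\frac{\phi'(\nu)}{\nu}T$.

We use spherical coordinates with $r=|x|$, polar angle $\theta\in[0,\pi]$ and frame $e_r,e_\theta,e_\varphi$. \emph{Axisymmetric} means equivariant under all rotations and reflections that fix the $x_3$-axis pointwise. On functions of $\theta$, a prime denotes $d/d\theta$.

\begin{proposition}\label{pro:limit}
There exist a smooth, convex, increasing Lipschitz function $\phi:[0,\infty)\to[0,\infty)$, an axisymmetric vector field $v$ and an axisymmetric function $\Pi$, both smooth on $\R^3\setminus\{0\}$ and homogeneous of degree one and zero, respectively, and numbers $c_*>0$ and $0<\delta<\theta_1<\pi$, such that $S:=\varepsilon(v)$ has the following properties.
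\begin{enumerate}[label=\rm(\alph*)]
\item $\divg v=0$, the eigenvalue $\lambda(S)$ is simple, and $\phi',\phi''>0$ on the range of $\nu(S)$.
\item With $H=\phi\circ\nu$ we have $\divg DH(S)=\nabla\big(\frac{c_*}2\log r+\Pi\big)$ in $\R^3\setminus\{0\}$.
\item $\nu(S)'>0$ on $(\delta,\pi)$. The only zero of $T(S)_{r\theta}$ in $(\delta,\pi)$ is $\theta_1$, and there $T(S)_{r\theta}'>0>T(S)_{rr}$.
\end{enumerate}
\end{proposition}

The proof is completed at the end of Section~\ref{sec:core}. In the present section we reduce it to an ordinary differential equation.

Away from the axis, an axisymmetric field of degree one can be written as
\[
v=\big(hx_1,\;hx_2,\;-2hx_3+k\,r\sin\theta\big)=r\,(Fe_r+Ge_\theta)
\]
with functions $h,k$ of $\theta$ and
\begin{equation}\label{FG}
F=h(1-3\cos^2\theta)+k\sin\theta\cos\theta,\qquad G=3h\sin\theta\cos\theta-k\sin^2\theta .
\end{equation}
Put $w:=h'+k$. The condition $\divg v=0$ reads $(G\sin\theta)'=-3F\sin\theta$, or equivalently
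\begin{equation}\label{kin}
h'=w-k,\qquad k'=3\cot\theta\,(w-k).
\end{equation}
A solution $(h,k,w)$ of~\eqref{kin} will be called a \emph{profile}. It is \emph{regular} at a pole if $h$ extends to a smooth even and $k$ to a smooth odd function about that pole. Then $v$ is smooth there. From \eqref{FG} and~\eqref{kin} we get
\begin{equation}\label{Fprime}
F'=w+2G,\qquad G'=3h\cos2\theta-k\sin2\theta .
\end{equation}
The non-zero components of $S=\varepsilon(v)$ are
\[
S_{rr}=F,\qquad S_{r\theta}=\tfrac12F',\qquad S_{\theta\theta}=-F-h,\qquad S_{\varphi\varphi}=h .
\]
Using $e_r'=e_\theta$ and $e_\theta'=-e_r$, we find
\[
S'=w'\,e_r\odot e_\theta+h'\,(e_\varphi\otimes e_\varphi-e_\theta\otimes e_\theta).
\]

The profile $(-\frac13,0,0)$ gives the uniaxial strain $S_0=e_3\otimes e_3-\frac13I$. All strains below are close to $S_0$. So $\lambda$ is simple, and $n=\cos\psi\,e_r+\sin\psi\,e_\theta$ for an angle $\psi$. Put
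\[
b:=S_{\theta\theta}-S_{\varphi\varphi}=-F-2h,\qquad d:=-\lambda-2h .
\]
The formula for $S'$ gives
\begin{equation}\label{mono}
(|S|^2)'=F'w'-2bh',\qquad\lambda'=\sin\psi\,(w'\cos\psi-h'\sin\psi).
\end{equation}
With $n^\perp=-\sin\psi\,e_r+\cos\psi\,e_\theta$ we have
\[
S=\tfrac32\lambda\big(n\otimes n-\tfrac13I\big)+\tfrac d2\big(n^\perp\otimes n^\perp-e_\varphi\otimes e_\varphi\big).
\]
In particular $F'=(3\lambda-d)\sin\psi\cos\psi$, and by~\eqref{T}
\begin{equation}\label{alpha}
\begin{aligned}
\alpha:=2T_{r\theta}&=F'+(1-\mu)\,d\sin\psi\cos\psi=\Big(1+\frac{(1-\mu)d}{3\lambda-d}\Big)F',\\
T_{rr}&=F-\tfrac12(1-\mu)\,d\sin^2\psi .
\end{aligned}
\end{equation}
Since $d$ is small, $\alpha$ has the sign of $F'$. We set $E:=\alpha'+\alpha\cot\theta+6T_{rr}$. By \eqref{Fprime}, \eqref{alpha} and $\divg v=0$,
\begin{equation}\label{E}
E=w'+w\cot\theta+(1-\mu)\Big[\frac{(d\sin\psi\cos\psi\sin\theta)'}{\sin\theta}-3d\sin^2\psi\Big].
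\end{equation}

For an axisymmetric field $\Sigma$ of symmetric matrices, homogeneous of degree $\kappa$, we have on $r=1$
\begin{equation}\label{div}
\begin{aligned}
(\divg\Sigma)_r&=\Sigma_{r\theta}'+\Sigma_{r\theta}\cot\theta+(\kappa+3)\Sigma_{rr}-\tr\Sigma,\\
(\divg\Sigma)_\theta&=\Sigma_{\theta\theta}'+(\Sigma_{\theta\theta}-\Sigma_{\varphi\varphi})\cot\theta+(\kappa+3)\Sigma_{r\theta}.
\end{aligned}
\end{equation}
Take $\Sigma=aT$, where $a$ is a smooth axisymmetric function on $\Sph$. The tangential part of $\divg\Sigma$ is a smooth axisymmetric field on $\Sph$, hence the gradient of a smooth axisymmetric function $\Pi$. Therefore $\divg(aT)=\nabla(\frac{c_*}2\log r+\Pi)$ holds as soon as
\begin{equation}\label{ode}
\alpha a'+Ea=c_* .
\end{equation}
We shall find a profile and a positive solution of~\eqref{ode} for which both $\nu$ and $a\nu$ increase with $\theta$. The function $\phi$ is then defined by $\phi'(\nu)=a\nu$.

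\section{The outer profile}\label{sec:outer}

We first linearize at $S_0$, where
\[
\psi=-\theta,\quad\alpha=F'=-\sin2\theta,\quad b=\sin^2\theta,\quad d=E=0,\quad\nu^2=\tfrac23 .
\]
Consider the profile $(-\frac13,0,0)+\eta\,(h_1,k_1,w_1)$ and define
\begin{equation}\label{lin}
\begin{aligned}
\ell&:=-w_1'\sin\theta\cos\theta-h_1'\sin^2\theta,\\
E_1&:=w_1'+w_1\cot\theta+(1-\mu)\,\ell\sin\theta\cos\theta .
\end{aligned}
\end{equation}
Up to errors $O(\eta^2)$, \eqref{mono} gives $\lambda'=\eta\ell$ and $(|S|^2)'=2\eta\ell$. To the same order, $d$ is the difference between the horizontal radial strain $h+h'\sin\theta\cos\theta$ and $h$. So $d=\eta h_1'\sin\theta\cos\theta$, while $d'=-\eta(\ell+2h_1')$ by the definition of $d$. The bracket in~\eqref{E} thus becomes $-d'\sin\theta\cos\theta-2d=\eta\ell\sin\theta\cos\theta$. We obtain
\begin{equation}\label{exp}
E=\eta E_1+O(\eta^2),\qquad(\log\nu)'=\tfrac32\eta\ell+O(\eta^2).
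\end{equation}
If $c_*\approx\eta$ and $a\approx1$, then~\eqref{ode} suggests $(\log(a\nu))'\approx\eta\ell^*$, where
\[
\ell^*:=\frac{E_1-1}{\sin2\theta}+\frac32\,\ell .
\]

\begin{lemma}\label{lem:outer}
There is a smooth profile $(h_1,k_1,w_1)$ on $(0,\pi]$, regular at $\pi$, such that:
\begin{enumerate}[label=\rm(\alph*)]
\item $E_1(\pi/2)=E_1(\pi)=1$;
\item $\ell/\sin\theta$ and $\ell^*/\sin\theta$ extend to positive continuous functions on $(0,\pi]$;
\item $h_1(0+)=0$, and for small $\theta$ we have, with $\tau=\tan\theta$ and some $C_0\in\R$,
\[
w_1=\tfrac15\tau^{-1/2}+C_0-\tfrac1{25}\tau^{3/2},\qquad k_1=\tfrac6{25}\tau^{-1/2}+C_0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On $[\pi/4,\pi]$ we take
\begin{equation}\label{explicit}
\begin{gathered}
w_1=-\frac{\sin\theta}{1-\cos\theta},\qquad h_1'=-\frac{\sin\theta}{2(1-\cos\theta)^2},\\
k_1=\frac{\sin\theta\,(2\cos\theta-1)}{2(1-\cos\theta)^2}.
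\end{gathered}
\end{equation}
These functions solve~\eqref{kin} and are regular at $\pi$. They satisfy $w_1'+w_1\cot\theta=1$ and $\ell=\frac12\sin\theta$, so that $\ell^*=(1-\frac\mu4)\sin\theta$. This gives (a), and (b) on $[\pi/4,\pi]$.

For $\theta<\pi/2$ we use the variable $\tau=\tan\theta$ and write
\[
w_1=X-\frac Y\tau,\qquad k_1=X+\frac Y{\tau^3},\qquad g:=\ell\cos^2\theta .
\]
Then the second equation in~\eqref{kin} and the definition of $\ell$ are equivalent to
\begin{equation}\label{XY}
\frac{dX}{d\tau}=-\frac g\tau,\qquad\frac{dY}{d\tau}=\tau^2g .
\end{equation}
Substitution in~\eqref{lin} gives $\tau E_1=X+\tau Y-\big((1+\tau^2)^2-(1-\mu)\tau^2\big)g$. Hence
\begin{equation}\label{ineq}
\tau\ell^*\sin2\theta=X+\tau Y-\tau-\big((1-\tau^2)^2+\mu\tau^2\big)g .
\end{equation}
For the profile~\eqref{explicit} one has
\[
X=-\tfrac12\sin\theta,\qquad Y=\frac{(1+\cos\theta)^2}{2\cos\theta},\qquad g=g_0:=\tfrac12\sin\theta\cos^2\theta\le\tfrac15 .
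\]
The values at $\tau=1$ are $X_*=-\frac{\sqrt2}4$ and $Y_*=1+\frac{3\sqrt2}4\in(2.06,2.07)$. Note that $X_*+Y_*-1=\frac{\sqrt2}2$.

We want $Y$ to vanish at $\tau=0$. Since the coefficient of $g$ in~\eqref{ineq} is small near $\tau=1$, we place most of the mass of $g$ there. Let $\tau_0=\frac{19}{20}$. Let $\chi$ be smooth with $0\le\chi\le1$, $\chi=0$ on $(0,\tau_0]$ and $\chi=1$ near $1$. On $(0,1]$ put
\[
g:=\tfrac1{10}(1-\chi)\tau^{-1/2}+\chi g_0+g_1 ,
\]
where $g_1\in C_c^\infty(\tau_0,1)$ is chosen such that
\[
0\le\tau^2g_1\le42,\qquad\int_0^1\tau^2g\,d\tau=Y_* .
\]
This is possible because the first two terms contribute at most $0.05$ to the integral, and $42(1-\tau_0)>Y_*$. Solve~\eqref{XY} with the values $X_*,Y_*$ at $\tau=1$. The result continues~\eqref{explicit} smoothly, and $Y(\tau)=\int_0^\tau s^2g\,ds$. On $(0,\tau_0]$ we have $X=\frac15\tau^{-1/2}+C_0$ and $Y=\frac1{25}\tau^{5/2}$. This gives (c) with $h_1(\theta):=\int_0^\theta(w_1-k_1)$.

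Clearly $\ell>0$, so it remains to see that~\eqref{ineq} is positive. Note that $X(\tau)\ge X_*+Y_*-Y(\tau)$ for $\tau\le1$. On $[\tau_0,1]$ this yields
\[
X+\tau Y-\tau\ge\tfrac{\sqrt2}2+(1-\tau)(1-Y)\ge\tfrac{\sqrt2}2-\tfrac{1.07}{20}>0.65,
\]
whereas
\[
\big((1-\tau^2)^2+\mu\tau^2\big)g\le43\,\big((\tau_0^{-1}-\tau_0)^2+\mu\big)<0.55 .
\]
On $(0,\tau_0]$ the coefficient of $g$ in~\eqref{ineq} is at most $1$ in modulus, and
\begin{align*}
X+\tau Y-\tau&\ge X(\tau_0)-1+2g(\tau)-2g(\tau_0)\\
&\ge\tfrac{\sqrt2}2-0.04-0.21+2g(\tau)>g(\tau).\qedhere
\end{align*}
\end{proof}

Next we solve the nonlinear equation away from the pole $\theta=0$.

\begin{lemma}\label{lem:bulk}
Fix $\theta_0\in(0,\pi/4)$. For all small $\eta>0$ there is a smooth profile on $[\theta_0,\pi]$, regular at $\pi$ and equal to $(-\frac13,0,0)+\eta(h_1,k_1,w_1)$ on $[\theta_0,3\pi/4]$, for which~\eqref{ode} has a solution $a=1+O(\eta)$ with $c_*=\eta+O(\eta^2)$. The functions $\nu$ and $a\nu$ are smooth functions of $\cos\theta$ with strictly negative derivative. The only zero of $\alpha$ in $[\theta_0,\pi)$ is a point $\theta_1=\frac\pi2+O(\eta)$, where $\alpha'>0>T_{rr}$.
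\end{lemma}

\begin{proof}
Let $k_2$ be smooth, supported in $(3\pi/4,\pi]$ and equal to $\theta-\pi$ near $\pi$. By~\eqref{kin} it determines a profile $(h_2,k_2,w_2)$ which vanishes for $\theta\le3\pi/4$ and is regular at $\pi$, with $w_2'(\pi)=\frac43$. For $|s|\le\frac14$ consider
\[
(-\tfrac13,0,0)+\eta\,(h_1,k_1,w_1)+\eta s\,(h_2,k_2,w_2).
\]
The quantities $\nu$, $E=2e_r\cdot\divg T$ and $\hat\alpha:=-\alpha\sin\theta$ are smooth axisymmetric functions on the part $\theta\ge\theta_0$ of the sphere. Hence they are smooth functions of $\xi=\cos\theta\in[-1,\cos\theta_0]$, $\eta$ and $s$. In particular the expansions of $E$ and $\log\nu$ in $\eta$ hold with all derivatives in $\xi$. Moreover,
\[
\hat\alpha=2\xi(1-\xi^2)+O(\eta)\quad\text{in }C^2,\qquad\hat\alpha(-1)=0 .
\]
So $\hat\alpha$ has exactly two zeros, both simple, at $\theta=\pi$ and at some $\theta_1=\frac\pi2+O(\eta)$. At $\theta_1$ we have $\alpha'=2+O(\eta)$ and $T_{rr}=-\frac13+O(\eta)$. By Lemma~\ref{lem:outer}(a),
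\[
c_*:=E(\theta_1)=\eta+O(\eta^2),\qquad E(\pi)=\eta\big(1+\tfrac83s\big)+O(\eta^2).
\]

Equation~\eqref{ode} reads $\hat\alpha\,\partial_\xi a+Ea=c_*$. We apply Lemma~\ref{lem:ode}(a) in the variable $\xi$, once for $\theta\in[\theta_0,3\pi/4]$ and once for $\theta\in[3\pi/4,\pi]$, and multiply the second solution by $c_*/E(\pi)$. This gives two smooth solutions of~\eqref{ode}. Their values at $3\pi/4$ are $1+O(\eta)$ and $(1+\frac83s)^{-1}+O(\eta)$, and depend continuously on $s$. By the intermediate value theorem they agree for some $s=O(\eta)$. For this $s$ the two solutions join to a smooth solution $a=1+O(\eta)$. Lemma~\ref{lem:ode}(a) and~\eqref{exp} give, uniformly on $[\theta_0,\pi]$,
\[
-\partial_\xi\log\nu=\frac{3\eta\,\ell}{2\sin\theta}+O(\eta^2),\qquad-\partial_\xi\log(a\nu)=\frac{\eta\,\ell^*}{\sin\theta}+O(\eta^2).
\]
Both are positive for small $\eta$ by Lemma~\ref{lem:outer}(b).
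\end{proof}

\section{The soft core}\label{sec:core}

The outer profile is singular at $\theta=0$. We replace it on a small cone by the field with $F\equiv\frac23$. For this field
\begin{equation}\label{core}
\begin{gathered}
G=-2\tan\tfrac\theta2,\quad w=4\tan\tfrac\theta2,\quad h=-\tfrac13+\tan^2\tfrac\theta2,\quad b=-2\tan^2\tfrac\theta2,\\
\lambda=\tfrac23,\qquad\psi=\alpha=0,\qquad E=4 .
\end{gathered}
\end{equation}
Equation~\eqref{ode} then forces $a=c_*/4$, which is of order $\eta$. In this sense the cone is soft.

\begin{lemma}\label{lem:core}
If $\theta_0$ is small, then the following holds for all sufficiently small $\delta>0$ and $\eta:=4\tan(\delta/2)/w_1(\delta)$. There is a smooth profile on $[0,\theta_0]$ which is given by~\eqref{core} on $[0,\delta]$, equals $(-\frac13,0,0)+\eta(h_1,k_1,w_1)$ near $\theta_0$, has strain $S=S_0+O(\theta_0)$, and satisfies
\begin{equation}\label{signs}
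E>0,\quad E'\le0,\quad\nu'>0\quad\text{on }(0,\theta_0],\qquad\alpha<0\quad\text{on }(\delta,\theta_0].
\end{equation}
\end{lemma}

\begin{proof}
On $(0,\delta]$ the inequalities follow from \eqref{core} and~\eqref{mono}. Note that $\eta\sim\delta^{3/2}$.

\emph{Step 1: a profile with a corner.} Let $w=\eta w_1$ on $[\delta,\theta_0]$, and continue $h$ and $k$ from $[0,\delta]$ by~\eqref{kin}. By the choice of $\eta$ the function $w$ is continuous, so $F\in C^1$ and $F'(\delta)=0$. On $[\delta,\theta_0]$ we have
\begin{equation}\label{diff}
k-\eta k_1=C_\delta\sin^{-3}\theta,\quad C_\delta=O(\delta^4),\qquad h+\tfrac13-\eta h_1=O(\delta^2).
\end{equation}
Put $\varrho:=\eta\theta^{-1/2}$, so that $\varrho\le C\theta$ on $[\delta,\theta_0]$. We write $f=O_*(g)$ if $\theta^j|f^{(j)}|\le C_jg$ on this interval for all $j\ge0$. In this step all constants are independent of $\delta$ and $\theta_0$, and $o(1)$ is uniformly small when $\theta_0$ is small.

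By Lemma~\ref{lem:outer}(c), \eqref{diff} and~\eqref{FG},
\[
w,\,k,\,h'=O_*(\varrho),\qquad h+\tfrac13=O_*(\theta\varrho),\qquad F-\tfrac23,\;b=O_*(\theta^2).
\]
Thus $S=S_0+O(\theta)$. From $\tan2\psi=F'/(2F+h)$ we see that $\psi=O_*(\theta)$ and that $\psi$ has the sign of $F'$. Now~\eqref{mono} gives $\lambda'=O_*(\varrho)$. Since $\lambda(\delta)=\frac23$, it follows that $\lambda-\frac23$ and $d$ are $O_*(\theta\varrho)$. So the bracket in~\eqref{E} is $O_*(\theta\varrho)$, and
\begin{gather*}
w'=-\big(\tfrac1{10}+o(1)\big)\frac\varrho\theta<0,\qquad E=\big(\tfrac1{10}+o(1)\big)\frac\varrho\theta>0,\\
E'=-\big(\tfrac3{20}+o(1)\big)\frac\varrho{\theta^2}<0 .
\end{gather*}
By~\eqref{Fprime} we have $F''=w'-2+O(\theta^2)\le-1$. Hence $F'\le-(\theta-\delta)$ and $\psi\le0$. As $h'\sin\psi=O(\theta\varrho)$ is negligible against $w'$, \eqref{mono} shows that $\lambda'\ge0$.

Next we check that $(|S|^2)'>0$. We have
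\[
F'w'\ge\frac{(\theta-\delta)\varrho}{20\,\theta},\qquad|bh'|\le C\theta^2\varrho .
\]
By~\eqref{core}, $b(\delta)\le-\delta^2/2$ and $h'(\delta)\ge\delta/2$. On $[\delta,2\delta]$ we have $|b'|\le C\delta$ and $|h''|\le C$. So $bh'<0$ on $[\delta,(1+c_1)\delta]$ for some $c_1>0$ independent of $\delta$ and $\theta_0$. For $\theta\ge(1+c_1)\delta$ we have $F'w'\ge c\varrho>2|bh'|$ if $\theta_0$ is small. In both cases $(|S|^2)'>0$ by~\eqref{mono}.

We now fix $\theta_0$, so small that also $E_1>0>E_1'$ on $(0,\theta_0]$. We have shown that $E>0$, $E'<0$, $\nu'>0$ and $F''<0$ on the closed interval $[\delta,\theta_0]$, with one-sided values at $\delta$. From now on we mark the quantities of this step by a tilde.

\emph{Step 2: smoothing the corner.} Let $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$ and $\chi(s)=\big(1+\exp(\frac1s-\frac1{1-s})\big)^{-1}$ in between. Then $\chi$ is smooth and $\chi'\ge\chi(1-\chi)$. For small $\epsilon>0$ define $F$ and $G$ by
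\[
F=\tfrac23\ \text{ on }[0,\delta],\qquad F''=\chi\Big(\frac{\theta-\delta}\epsilon\Big)\tilde F'',\qquad G\sin\theta=-3\int_0^\theta F\sin .
\]
In this step constants may depend on $\delta$, but not on $\epsilon$. The new field is smooth, and $F'<0$ for $\theta>\delta$. We have $F\to\tilde F$ in $C^1$ as $\epsilon\to0$, and $F-\tilde F$ is affine on $[\delta+\epsilon,\theta_0]$. So the strict inequalities of Step~1 persist on that interval.

In the layer $[\delta,\delta+\epsilon]$ we abbreviate $\chi=\chi((\theta-\delta)/\epsilon)$, and likewise for $\chi'$. There $w'$ is bounded and $F',\psi=O(\epsilon\chi)$. By~\eqref{mono},
\[
(\nu^2)'=-2\mu\,\tilde b(\delta)\tilde h'(\delta)+O(\epsilon)>0 .
\]
To treat $E$, let $\gamma_j$ denote smooth functions of $(\theta,F,G,F')$. Both $h=F+G\cot\theta$ and $G'$ are such functions. By~\eqref{alpha} we have $E=6F+\gamma_1F''+\gamma_2F'$, where $\gamma_1>0$ at $F'=0$. Therefore
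\[
E'=\gamma_1F'''+\gamma_3(F'')^2+\gamma_4F''+\gamma_5F' .
\]
We insert $F''=\chi\tilde F''$ and compare with the same formula for $\tilde E'(\delta+)$. This gives
\[
E'=\epsilon^{-1}\gamma_1\tilde F''\chi'+\chi\,\big(\tilde E'(\delta+)+O(\epsilon)\big)+O\big(\chi(1-\chi)\big).
\]
The first term is at most $-c\,\epsilon^{-1}\chi(1-\chi)$ and absorbs the last. Hence $E'\le0$ in the layer for small $\epsilon$, and then also $E\ge E(\delta+\epsilon)>0$.

\emph{Step 3: gluing.} By~\eqref{diff}, if $\epsilon$ is small enough, our field differs on $[\theta_0/2,\theta_0]$ from that of the profile $(-\frac13,0,0)+\eta(h_1,k_1,w_1)$ by $O(\delta^2)$ in $C^4$. This is $o(\eta)$ as $\delta\to0$. We interpolate between the two functions $G$ with a fixed cut-off function and define $F$ by $(G\sin\theta)'=-3F\sin\theta$. By~\eqref{exp} we then have on this interval $E=\eta E_1+o(\eta)$ in $C^1$, $(\log\nu)'=\frac32\eta\ell+o(\eta)$ and $\alpha=-\sin2\theta+O(\eta)$. So~\eqref{signs} holds for small $\delta$.
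\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:limit}]
By Lemma~\ref{lem:outer}(c), $E_1\to\infty$ as $\theta\to0$. Fix $\theta_0$ as in Lemma~\ref{lem:core} with $E_1(\theta_0)>2$, and then take $\delta$ small. Lemmas~\ref{lem:bulk} and~\ref{lem:core} give a divergence-free field $v$ which is smooth on $\R^3\setminus\{0\}$ and satisfies~(c). They also give $c_*>0$ and a solution $a$ of~\eqref{ode} on $[\theta_0,\pi]$, with $aE>c_*$ at $\theta_0$.

Continue $a$ to $(\delta,\theta_0]$ as a solution of~\eqref{ode}. The function $z=a-c_*/E$ satisfies
\[
z'=\frac E{|\alpha|}\,z-\Big(\frac{c_*}E\Big)'\le\frac E{|\alpha|}\,z,\qquad z(\theta_0)>0 .
\]
Integrating backwards we find $z>0$ on $(\delta,\theta_0]$. Thus $a>0$ and $a'=Ez/|\alpha|>0$ there. By Lemma~\ref{lem:ode}(b), setting $a=c_*/4$ on $[0,\delta]$ yields a smooth solution of~\eqref{ode} on the whole sphere.

Since $\nu$ is strictly increasing on $[0,\pi]$, we can define $\phi'$ on $[\nu(0),\nu(\pi)]$ by $\phi'(\nu)=a\nu$. On $[\nu(0),\nu(\delta)]$ this is the linear function $\frac{c_*}4\nu$. For $\theta\in(0,\pi]$, both $\nu$ and $a\nu$ are smooth functions of $\cos\theta$ with negative derivative. Hence $\phi'$ is smooth on the closed interval, with $\phi'>0$ and $\phi''>0$. Extend $\phi'$ to a smooth, positive, bounded, non-decreasing function on $[0,\infty)$ and put $\phi(0)=0$. Then (a) holds. Moreover $DH(S)=aT$, so (b) follows from~\eqref{ode}.
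\end{proof}

\section{Passage to finite strain}\label{sec:finite}

In this section we prove Theorem~\ref{thm:convex}. We keep the notation of Proposition~\ref{pro:limit} and put $\mathcal A:=D^2H(S)$. This is a smooth field of positive definite operators on $\Sym$, homogeneous of degree zero.

Let $\mathcal X$ be the space of axisymmetric pairs $(V,q)\in C^{2,1/2}(\Sph,\R^3)\times C^{1,1/2}(\Sph)$. We extend $V$ and $q$ homogeneously with degree one and zero. Let $\mathcal Y$ be the space of axisymmetric pairs in $C^{0,1/2}(\Sph,\R^3)\times C^{1,1/2}(\Sph)$. The linearization of the limit problem is the operator
\[
\mathcal L:\mathcal X\to\mathcal Y,\qquad\mathcal L(V,q):=\Big(\divg\big(\mathcal A(\nabla V)^D\big)+\tfrac13\nabla q,\ \tfrac13\divg V\Big)\Big|_{\Sph}.
\]
We do not know whether $\mathcal L$ is onto. However, any missing directions are supplied by variations of $\phi$.

\begin{lemma}\label{lem:onto}
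$\mathcal L$ is a Fredholm operator. There are finitely many functions $\phi_1,\dots,\phi_J$ with $\phi_j(0)=0$ and $\phi_j'\in C_c^\infty(\nu(\delta),\nu(\pi))$ such that $\mathcal Y$ is spanned by the range of $\mathcal L$ and the pairs $\big(\divg D(\phi_j\circ\nu)(S),0\big)$.
\end{lemma}

\begin{proof}
Let $\xi\ne0$ be tangent to $\Sph$. If $V\cdot\xi=0$ and $\mathcal A(V\odot\xi)\xi+\frac13q\xi=0$, then multiplication by $V$ gives $V=0$, and then $q=0$. So $\mathcal L$ is elliptic on $\Sph$ in the sense of Douglis and Nirenberg. It is therefore Fredholm, and its range is the annihilator of a finite-dimensional space of smooth pairs, see \cite{DN} and \cite[\S19.5]{Hor}. By averaging over the symmetry group, the same is true in the axisymmetric class.

It suffices to show that a smooth axisymmetric pair $(z,\varpi)$ vanishes if it is $L^2(\Sph)$-orthogonal to the range of $\mathcal L$ and to all pairs of the stated form. Extend $z$ and $\varpi$ homogeneously with degree $-2$ and $-3$. The divergence of a vector field of degree $-2$ has integral zero over $\Sph$. So in what follows we may integrate by parts on $\Sph$ as in $\R^3$.

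Varying $q$ gives $\divg z=0$. This means $(z_\theta\sin\theta)'=0$, so $z=r^{-2}Z(\theta)e_r$. On $\Sph$ we then have
\[
\varepsilon(z)=Z\,(I-3e_r\otimes e_r)+Z'\,e_r\odot e_\theta .
\]
Since $\nu'>0$ on $(\delta,\pi)$, the fields $D(\phi_j\circ\nu)(S)$ range over all $\zeta T$ with $\zeta\in C_c^\infty(\delta,\pi)$. Hence
\[
0=T:\varepsilon(z)=T_{r\theta}Z'-3T_{rr}Z\qquad\text{on }(\delta,\pi).
\]
By Proposition~\ref{pro:limit}(c), every non-zero solution of this equation on $(\delta,\theta_1)$ or on $(\theta_1,\pi)$ is unbounded near $\theta_1$. Thus $Z=0$ on $(\delta,\pi)$.

Varying $V$ gives $\divg\Sigma=0$ for $\Sigma:=\mathcal A\varepsilon(z)-\frac13\varpi I$. On $(\delta,\pi)$, the first line of~\eqref{div} with $\kappa=-3$ now shows that $\varpi=0$. Since $\mathcal A$ is positive definite, the coefficient of $Z'$ in $\Sigma_{r\theta}$ is positive. So $Z'$, $\varpi$ and all components of $\Sigma$ are linear functions of $(Z,\Sigma_{r\theta},\Sigma_{\theta\theta})$ with smooth coefficients. By~\eqref{div}, this triple solves a linear first order system with smooth coefficients on $(0,\pi)$. It vanishes on $(\delta,\pi)$, hence everywhere.
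\end{proof}

For $s\in\R^J$ let $H_s:=(\phi+\sum_js_j\phi_j)\circ\nu$. If $s$ is small, then $H_s$ is non-negative, convex and uniformly Lipschitz on $\Sym$. It is also smooth with positive definite Hessian on a fixed conjugation-invariant neighbourhood $\mathcal O$ of the range of $S$. For $t>0$ and $Q\ne0$ we define
\begin{equation}\label{norm}
\begin{gathered}
U:=\sqrt{Q^TQ},\qquad m:=\tfrac13\tr U,\qquad S_t(Q):=t^{-2}\big(m^{-1}U-I\big),\\
N_{t,s}(Q):=m+t^3m\,H_s\big(S_t(Q)\big).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:norm}
For small $t>0$ and $s$, the function $N=N_{t,s}$ is an invariant norm. Its square is smooth with positive definite Hessian near every invertible $Q$ with $S_t(Q)\in\mathcal O$.
\end{lemma}

\begin{proof}
Regard $t^3mH_s(S_t)$ as a function of the singular values on $[0,\infty)^3$. It is symmetric and homogeneous of degree one. It is convex, being the perspective of a convex function. Since $m^{-1}U$ is bounded and $H_s$ is Lipschitz, its Lipschitz constant is $O(t)$. By von Neumann's theorem, $N$ and $N-\frac12m$ are invariant norms for small $t$.

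Smoothness near $Q$ is clear. By invariance we may assume that $Q=\diag(\sigma_1,\sigma_2,\sigma_3)$ with $\sigma_i>0$. Suppose that $D^2N(Q)(P,P)=0$. As $N-\frac12m$ is convex,
\[
0=3D^2m(Q)(P,P)=\sum_{i<j}\frac{(P_{ij}-P_{ji})^2}{\sigma_i+\sigma_j}.
\]
So $P$ is symmetric. Along symmetric directions $U$ is affine, and
\[
D^2N(Q)(P,P)=\frac1{tm}D^2H_s\big(S_t(Q)\big)(\hat P,\hat P),\qquad\hat P:=P-\frac{\tr P}{\tr Q}\,Q .
\]
Hence $P$ is a multiple of $Q$. It follows that $D^2(N^2)=2DN\otimes DN+2ND^2N$ is positive definite at $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Let $\gamma:=\frac32c_*>0$. We relate $p$ and $\beta$ to a small parameter $t>0$ by
\[
p=1+t^{-2},\qquad\beta=1-\gamma t^3 .
\]
Then $0<p(1-\beta)=O(t)$. We look for $u$ in the form
\[
u(x)=r^{\beta-1}\big(x+t^2V(x)\big).
\]
Its gradient is $\nabla u=r^{\beta-1}(I+t^2P)$, where
\[
P=\nabla V-\gamma t\,\big(e_r+t^2r^{-1}V\big)\otimes e_r
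\]
is homogeneous of degree zero. With $N=N_{t,s}$, the stress belonging to $\frac1pN^p$ is
\[
N(\nabla u)^{p-1}DN(\nabla u)=r^{-\gamma t}\,N(I+t^2P)^{1/t^2}\,DN(I+t^2P).
\]
We introduce an unknown $q$ for which the middle factor is $e^{tq}$. Thus $u$ solves the Euler--Lagrange system of $N^p$ in $\R^3\setminus\{0\}$ if $\Phi=(\Phi_1,\Phi_2)$ vanishes, where
\begin{align*}
\Phi_1(t,s,V,q)&:=t^{-1}\divg\big(r^{-\gamma t}e^{tq}DN(I+t^2P)\big)\big|_{\Sph},\\
\Phi_2(t,s,V,q)&:=\big(t^{-2}\log N(I+t^2P)-tq\big)\big|_{\Sph}.
\end{align*}

For $Q=I+t^2P$ the matrix $U$ equals $I+\frac12t^2(P+P^T)$ plus $t^4$ times a smooth function of $(t,P)$. Hence $S_t(Q)$ equals $P^D$ plus $t^2$ times a smooth function. For $P$ near the range of $\nabla v$, it follows from~\eqref{norm} that
\begin{align*}
N(I+t^2P)&=1+\tfrac13t^2\tr P+t^3H_s(P^D)+t^4\mathcal R(t,s,P),\\
DN(I+t^2P)&=\tfrac13I+t\,DH_s(P^D)+t^2\,\partial_P\mathcal R(t,s,P),
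\end{align*}
where $\mathcal R$ is smooth, also across $t=0$. Consequently $\Phi$ extends to a $C^1$ map from a neighbourhood of $(0,0,v,-3\Pi)$ in $\R\times\R^J\times\mathcal X$ to $\mathcal Y$, and
\[
\Phi(0,s,V,q)=\Big(\divg DH_s\big((\nabla V)^D\big)+\tfrac13\nabla(q-\gamma\log r),\ \tfrac13\divg V\Big)\Big|_{\Sph}.
\]
By Proposition~\ref{pro:limit}, $\Phi(0,0,v,-3\Pi)=0$. By Lemma~\ref{lem:onto}, the derivative with respect to $(s,V,q)$ at this point is onto and has finite-dimensional kernel. The implicit function theorem gives, for every small $t>0$, a zero $(s_t,V_t,q_t)$ of $\Phi(t,\cdot)$, which tends to $(0,v,-3\Pi)$ as $t\to0$.

Let $u$ be the corresponding map. It converges to the identity in $C^2_{\rm loc}(\R^3\setminus\{0\})$ as $t\to0$. So for small $t$ we have $\det\nabla u>0$, and $u/|u|$ is a diffeomorphism of $\Sph$. By homogeneity, $u$ is a homeomorphism of $\R^3$ and a diffeomorphism of $\R^3\setminus\{0\}$. Moreover $S_t(\nabla u)\in\mathcal O$. By Lemmas~\ref{lem:norm} and~\ref{lem:smooth} there is a regular invariant norm $\|\cdot\|$ which coincides with $N_{t,s_t}$ near $\nabla u(\Sph)$, and hence near the whole range of $\nabla u$.

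Put $f:=\|\cdot\|^p$. Then $\divg Df(\nabla u)=0$ in $\R^3\setminus\{0\}$. This system is elliptic and $u\in C^{2,1/2}_{\rm loc}(\R^3\setminus\{0\})$, so $u$ is smooth away from $0$ by Schauder theory. For small $t$ we have $u\in W^{1,p}_{\rm loc}(\R^3)$ and $|Df(\nabla u)|\le Cr^{-\gamma t}$ with $\gamma t<1$. The flux through small spheres tends to zero, so the system holds weakly in $\R^3$. Since $f$ is strictly convex with $p$-growth, $u$ is the unique minimizer in $u+W_0^{1,p}(\Omega,\R^3)$.
\end{proof}

\section{The stored energy}\label{sec:energy}

For a function $g$ on $\M$ we define
\[
g^\sharp(Q):=g(Q^{-1})\det Q=g\Big(\frac{(\cof Q)^T}{\det Q}\Big)\det Q,\qquad Q\in\Mp .
\]
If $g$ is convex, the last expression is jointly convex in $(\cof Q,\det Q)$, so $g^\sharp$ is polyconvex. With $P=Q^{-1}$ one computes
\begin{equation}\label{sharp}
\begin{aligned}
Q^TDg^\sharp(Q)&=\big(g(P)I-Dg(P)P^T\big)\det Q,\\
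Dg^\sharp(Q)Q^T&=\big(g(P)I-P^TDg(P)\big)\det Q .
\end{aligned}
\end{equation}
Let $p>3p_0+3$ be large, let $u$ be given by Theorem~\ref{thm:convex}, and let $f=\|\cdot\|^p$.

\begin{lemma}\label{lem:inverse}
Let $\Lambda>0$ and $y_0:=\Lambda^{-1}u^{-1}$. Let $y\in W^{1,p}(B,\R^3)$ satisfy $\det\nabla y>0$ a.e., $y=y_0$ on $\partial B$ and $y\ne y_0$. Then
\[
\int_Bf^\sharp(\nabla y_0)\,dx<\int_Bf^\sharp(\nabla y)\,dx .
\]
\end{lemma}

\begin{proof}
The domain $\Omega:=y_0(B)$ is bounded and smooth, and $y_0^{-1}=\Lambda^\beta u$. The left-hand side equals $\int_\Omega f(\nabla y_0^{-1})\,dx$, which is finite. So we may assume that the right-hand side is finite too. Then Theorem~\ref{thm:ball} applies. It gives $y^{-1}\in y_0^{-1}+W^{1,p}_0(\Omega,\R^3)$ and
\[
\int_Bf^\sharp(\nabla y)\,dx=\int_\Omega f(\nabla y^{-1})\,dx .
\]
By Theorem~\ref{thm:convex} and the homogeneity of $f$, the map $\Lambda^\beta u$ is the unique minimizer of the last integral in this class.
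\end{proof}

By homogeneity, the gradients of $u$ and $u^{-1}$ lie in a cone
\[
\mathcal C_K:=\{Q\in\Mp:|Q|^3\le K\det Q\}.
\]
We now construct an energy which, up to a constant, touches $f$ from above at one end of this cone and $f^\sharp$ at the other.

\begin{lemma}\label{lem:W}
There are constants $L,\Lambda_0>0$ and an energy $W$ satisfying \ref{H1}--\ref{H5} such that $W=W_0$ on $\mathcal K$,
\begin{equation}\label{above}
W\ge\max\{W_0,\;f-L,\;f^\sharp-L\}\qquad\text{on }\Mp,
\end{equation}
and for all $Q\in\mathcal C_K$ with $|Q|\ge\Lambda_0$
\begin{equation}\label{touch}
W(Q)=f(Q)-L,\qquad W(Q^{-1})=f^\sharp(Q^{-1})-L .
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta:\M\to[0,1]$ be the product of a smooth cut-off function of $|Q|$ and one of $\det Q/|Q|^3$. We choose it equal to $1$ on $\mathcal C_K\cap\{|Q|\ge2\}$ and supported in $\mathcal C_{2K}\cap\{|Q|\ge1\}$. The functions $\zeta|Q|^2$ and $\zeta|Q^{-1}|^2\det Q$ have bounded second derivatives, while $D^2f\ge c>0$ for $|Q|\ge1$. So we can fix $\epsilon>0$ such that $W_0-\epsilon|Q|^2$ is polyconvex and
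\[
f_1:=f-\epsilon\zeta|Q|^2,\qquad f_2:=f-\epsilon\zeta|Q^{-1}|^2\det Q
\]
are convex on $\M$. On $\Mp$ define
\begin{align*}
W_1&:=f_1+\epsilon|Q|^2=f+\epsilon\big(1-\zeta(Q)\big)|Q|^2,\\
W_2&:=f_2^\sharp+\epsilon|Q|^2=f^\sharp+\epsilon\big(1-\zeta(Q^{-1})\big)|Q|^2 .
\end{align*}
Let $M$ be the convolution of $\max\{z_0,z_1,z_2\}$ with a radial mollifier on $\R^3$ supported in the ball of radius $\frac12$. It is smooth, convex and non-decreasing in each variable, and it commutes with adding the same number to all variables. Moreover $\max\le M\le\max+1$, and $M=z_i$ whenever $z_i$ exceeds the other two variables by at least~$1$. We put
\[
W:=M(W_0,\,W_1-L,\,W_2-L),
\]
with $L$ so large that $W=W_0$ on $\mathcal K$.

Properties \ref{H1}, \ref{H2} and~\eqref{above} are immediate. Property~\ref{H3} follows from
\[
W-\epsilon|Q|^2=M\big(W_0-\epsilon|Q|^2,\,f_1-L,\,f_2^\sharp-L\big).
\]
Let $\Psi(Q):=|Q|^p+|Q^{-1}|^p\det Q$. Then
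\[
f+f^\sharp\sim\Psi\ge c\,\big(1+|Q|^p+(\det Q)^{1-p/3}\big).
\]
By \eqref{W0}, \eqref{sharp} and $p>3p_0+3$, we have $W_i+|DW_iQ^T|+|Q^TDW_i|\le C\Psi$ for $i=0,1,2$. Together with~\eqref{above} this gives~\ref{H4}. It also gives~\ref{H5}, because $DW$ is a convex combination of the $DW_i$.

Finally let $Q\in\mathcal C_K$ with $|Q|$ large, so that all singular values of $Q$ are comparable to $|Q|$. At $Q$ we have $W_1=f\sim|Q|^p$, while $W_0+W_2\le C|Q|^{p_0}$. At $Q^{-1}$ we have $W_2=f^\sharp\sim|Q|^{p-3}$, while $W_0+W_1\le C|Q|^{3p_0}$. This proves~\eqref{touch}.
\end{proof}

\begin{proof}[Proof of the Main Theorem~\ref{thm:main}]
Let $W$ be given by Lemma~\ref{lem:W} and put
\[
y_+:=\Lambda u,\qquad y_-:=\Lambda^{-1}u^{-1}.
\]
Assertion (i) follows from Theorem~\ref{thm:convex}. For large $p$, the restrictions of $u$ and $u^{-1}$ to $\partial B$ are smooth and $C^1$-close to the identity. They extend to smooth maps on $\overline B$ which are $C^1$-close to the identity, and such maps are orientation-preserving embeddings. This gives~(ii).

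Since $\beta<1$, the matrices $\nabla u$ and $(\nabla(u^{-1}))^{-1}$ are bounded away from zero on $B\setminus\{0\}$. They lie in $\mathcal C_K$. So for large $\Lambda$, \eqref{touch} yields
\[
W(\nabla y_+)=f(\nabla y_+)-L,\qquad W(\nabla y_-)=f^\sharp(\nabla y_-)-L\qquad\text{on }B\setminus\{0\}.
\]
In particular both maps have finite energy. Let $y\in W^{1,1}(B,\R^3)$ have finite energy. Then $\det\nabla y>0$ a.e., and $y\in W^{1,p}(B,\R^3)$ by~\ref{H4}. If $y=y_+$ on $\partial B$ and $y\ne y_+$, then~\eqref{above} and Theorem~\ref{thm:convex} give
\[
\mathcal W(y)\ge\int_Bf(\nabla y)\,dx-L|B|>\int_Bf(\nabla y_+)\,dx-L|B|=\mathcal W(y_+).
\]
If $y=y_-$ on $\partial B$ and $y\ne y_-$, then~\eqref{above} and Lemma~\ref{lem:inverse} give
\[
\mathcal W(y)\ge\int_Bf^\sharp(\nabla y)\,dx-L|B|>\int_Bf^\sharp(\nabla y_-)\,dx-L|B|=\mathcal W(y_-).
\]
This proves (iii).
\end{proof}

\end{document}
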